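\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Teo}[Def]{Theorem}
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Exa}[Def]{Example}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\inc}{\mathrm{in}}
\newcommand{\pa}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The generalized Nash problem for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Each divisorial valuation $v$ of a normal complex surface determines an
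irreducible set of arcs $N(v)$, and the generalized Nash problem asks
when $N(w)\subset N(v)$. We solve it for all normal surfaces by a
finite combinatorial criterion on the resolution graph, and show that
the contact orders along the components of a resolution stratify the
space of arcs. Over a smooth point we obtain the answer in closed form:
there is one inequality for each vertex on the path joining the two
divisors in the dual tree, and it can be read from their Enriques
diagrams.
\end{abstract}

\section*{Introduction}

In the 1960's J. Nash \cite{Nash} attached to each exceptional divisor
of a resolution the closure of the family of arcs which lift through
it, and conjectured that for the minimal resolution of a surface none
of these families contains another. This was proved by J. Fern\'andez
de Bobadilla and M. Pe Pereira \cite{FP12} (see also \cite{dFD16}).
The construction applies to every divisorial valuation $v$ and gives
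its \emph{maximal divisorial set} $N(v)$ (\cite{ELM}, \cite{Ish}).
S. Ishii \cite[3.10]{Ish} asked for which pairs $N(w)\subset N(v)$.
This is known as the \emph{generalized Nash problem}.

Answers are known for invariant valuations on toric varieties
\cite{Ish}, on determinantal varieties \cite{Doc} and on non-rational
varieties with a torus action of complexity one \cite{BLM}. For
arbitrary valuations the problem has remained open even on the plane
(\cite{FPP}, \cite{FP18}). There, a strict inclusion
$N(w)\varsubsetneq N(v)$ implies $v\le w$ on all functions \cite{Ple}
and $A(v)<A(w)$, where $A$ is the log discrepancy \cite{ELM}.
Fern\'andez de Bobadilla, Pe Pereira and P. Popescu-Pampu \cite{FPP}
showed that these conditions do not suffice, even in a refined form.
They also proved that for prime divisors the answer depends only on
the combinatorial type of the pair. Their proof builds on \cite{Bob},
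where the Nash problem is shown to be topological by means of branched
covers of surface germs.

The question belongs to the study of specializations of infinitely
near points. J. Ro\'e \cite{Roe} studied the closures of the varieties
of clusters with a given Enriques diagram, and found that these
varieties do not form a stratification. M. Alberich-Carrami\~nana and
Ro\'e \cite{AR} determined the adjacencies of plane curve singularities
given by linear deformations. For prime divisors, the inclusions
$N(w)\subset N(v)$ are the adjacencies of plane branches given by
$\delta$-constant deformations which fix the free points \cite{FPP}.

Here we solve the generalized Nash problem for normal complex surfaces.
Over a smooth point the answer is the following (Theorem \ref{smooth}).
Let $v$ and $w$ be multiples of the valuations of two prime divisors
$E$ and $F$. For a prime divisor $G$, let $\lambda_G(w)$ be the largest
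real number with $\lambda_G(w)\,\nu_G\le w$. Then \emph{$N(w)\subset
N(v)$ if and only if
$$A(v)\le \lambda_G(w)\,A(G)$$
for every $G$ on the path from $E$ to $F$ in the dual tree, with strict
inequality for $G\ne E$.} The two classical conditions are the cases
$G=E$ and $G=F$. Over a singular point the answer is a finite search
rather than a formula (Theorem \ref{main}): the inclusion holds if and
only if $w$ and $v$ are joined by a tree of branched covers of the
exceptional curves, and these trees can be listed from the resolution
graph. The same theorem shows that, unlike varieties of clusters, the
sets of arcs with given contact orders do form a stratification.

Section \ref{pre} fixes notation and states the results we need on
arcs and on covers of the line. In section \ref{trees} we define the
trees and establish their numerical properties. Section \ref{strata}
contains the proof of Theorem \ref{main}. There we resolve wedges, as
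is customary since \cite{LJ}, and for the converse we smooth a tree by
logarithmic deformation theory, adapting the method used by T. Nishinou
and B. Siebert \cite{NS} for rational curves in toric varieties. In
section \ref{plane} we deduce Theorem \ref{smooth}. Section
\ref{contact} applies the results to contact loci and jet schemes.

\section{Preliminaries}
\label{pre}

We work over $\C$. Let $X$ be a normal affine surface, smooth away from
a point $O$; we shrink $X$ around $O$ whenever convenient. A
\emph{model} consists of a projective resolution $\pi:Y\to X$, which is
an isomorphism away from $O$ and such that $\pi^{-1}(O)$ is a curve,
and a simple normal crossing divisor $D=\sum_{k\in I}D_k$ containing
$\pi^{-1}(O)$. We require that all components meet $\pi^{-1}(O)$, and
that two components meet in at most one point, which lies over $O$. The
\emph{graph} of the model is the dual graph of $D$, with the genus and
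self-intersection of each exceptional component.

A \emph{site} is either a component or a double point of $D$. Thus one
or two components pass through each site. Let $(\nu_k)_{k\in I}$ be the
standard basis of $\Z^I$. For $\eta=\sum\eta_k\nu_k$ and
$Z=\sum z_kD_k$ we put $\eta(Z)=\sum\eta_kz_k$. Let $\Sigma$ be the set
of vectors $w\in\Z_{\ge0}^I$ whose support consists exactly of the
components through some site, which we call the site of $w$. We say
that $w$ is \emph{centred at $O$} if its site lies over $O$.

By an \emph{arc} we mean a point, closed or not, of the arc scheme
$X_\infty$. An arc which is not contained in $\pi(D)$ lifts uniquely to
$Y$. For $w\in\Sigma$, let $N^\circ(w)$ be the set of those whose lift
has contact order $w_k$ with $D_k$ for all $k$, and let $N(w)$ be its
closure. It is irreducible, and it is the maximal divisorial set of the
monomial valuation with weights $w$, which we also denote $w$
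(\cite{ELM}, \cite[3.4]{Ish}). Any two nontrivial divisorial valuations
whose centres contain $O$ belong to $\Sigma$ for a suitable model, so
it is enough to compare the sets $N(w)$, $w\in\Sigma$.

The intersection form on $\pi^{-1}(O)$ is negative definite, so we can
fix a divisor $H=\sum h_kD_k$ with all $h_k>0$ and $H\cdot D_i<0$ for
all exceptional $D_i$. Replacing $H$ by a multiple, we assume that
$\O_Y(-H)$ and all $\O_Y(-H-D_k)$ are generated by ideals of $\O(X)$.
The contact orders of an arc are then differences of its orders along
these ideals. In particular every $N^\circ(w)$ is locally closed.

Let $A(D_k)\ge1$ be the log discrepancy of $D_k$ with respect to the
minimal resolution $X'$ of $X$, and put $A(\eta)=\sum\eta_kA(D_k)$. If
$O$ is smooth then $X'=X$. The divisor $K_Y+D-\sum A(D_k)D_k$ is the
pullback of $K_{X'}$, which has nonnegative degree on exceptional
curves. Hence, if $D_i$ is exceptional and rational and contains $r$
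double points of $D$, adjunction gives
\begin{equation}
\label{adj}
\textstyle\sum_k A(D_k)\,D_k\cdot D_i\le r-2 .
\end{equation}

A \emph{wedge} is a morphism $\Spec K[[s,t]]\to X$, with $K\supset\C$ a
field; equivalently, a morphism $\Spec K[[s]]\to X_\infty$. The images
of the closed and of the generic point are its \emph{special} and
\emph{generic arcs}. For an arc $z$, let $d_n(z)$ be the dimension of
the closure of its image in the scheme of $n$-jets of $X$. By
\cite[\S10]{dFD20}, $z$ is a stable point if and only if $2n-d_n(z)$ is
bounded. So A. Reguera's curve selection lemma \cite[4.8]{Reg} reads as
follows.

\begin{Pro}
\label{csl}
Let $N\subset X_\infty$ be closed and irreducible, and let $z\in N$ be
an arc other than its generic point, with $2n-d_n(z)$ bounded. Then
there is a wedge whose special arc is $z$ and whose generic arc lies in
$N\setminus\overline{\{z\}}$.
\end{Pro}

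We say that $r$ partitions of an integer $\delta\ge1$ are
\emph{realizable} if they are the lists of multiplicities in $r$
distinct fibres of a morphism $\P^1\to\P^1$ of degree $\delta$.
Ramification elsewhere is allowed. If the partitions have $\ell$ parts
in all, the Riemann--Hurwitz formula requires
\begin{equation}
\label{rh}
b:=\ell-\delta(r-2)-2\ge0 .
\end{equation}
By Riemann's existence theorem, they are realizable if and only if
there are $r$ permutations of $\delta$ letters with these cycle types
and $b$ transpositions, which together have product $1$ and generate a
transitive group. This is a finite condition, and it does not depend on
the position of the $r$ points. We shall need one case of it.

\begin{Pro}
\label{zannier}
Consider two partitions of $\delta$ with $\ell$ parts in all, and let
$g$ be the greatest common divisor of these parts. If
$1\le c\le \ell-1\le\delta/g$, then the two partitions together with
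$(c,1,\dots,1)$ are realizable.
\end{Pro}
\begin{proof}
For $c=\ell-1$ this is due to G. Boccara \cite{Boc} and U. Zannier
\cite{Zan}; see also \cite[\S3]{PZ}. For smaller $c$, write the cycle
of length $\ell-1$ as a product of a cycle of length $c$ and $\ell-1-c$
transpositions.
\end{proof}

\section{Trees of covers}
\label{trees}

Fix a model. Our trees are finite and oriented, and every vertex has
exactly one incoming edge. One edge, the \emph{root}, has no initial
vertex. Edges with no final vertex are allowed, and are called
\emph{ends}. A single edge is a tree, which we call trivial.

\begin{Def}
\label{deftree}
A \emph{tree of covers} is a tree in which every edge $e$ carries a
site and a \emph{slope} $\eta_e\in\Z^I$, supported on the components
through that site. The slopes of the ends must belong to $\Sigma$; the
others may have negative entries. Every vertex is of one of two kinds.
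Below, $\eta_\inc$ is the incoming slope and sums run over the outgoing
edges.
\begin{enumerate}
\item A \emph{splitting}. There are at least two outgoing edges, they
have the same site as the incoming edge, and $\eta_\inc=\sum\eta_e$.
\item A \emph{cover} of degree $\delta\ge1$ of a rational exceptional
component $D_i$. The site of each adjacent edge is $D_i$ or a double
point on $D_i$. An adjacent edge with site $D_i\cap D_j$ and slope
$\eta$ has \emph{multiplicity} $\eta_j$ if it is outgoing and $-\eta_j$
if it is incoming. At each double point on $D_i$ the multiplicities are
positive and add up to $\delta$, and the resulting partitions are
realizable. Moreover, for every $Z$ supported on $D$,
\begin{equation}
\label{bal}
\eta_\inc(Z)=\textstyle\sum\eta_e(Z)-\delta\,Z\cdot D_i .
\end{equation}
\end{enumerate}
For $w,v\in\Sigma$, a tree \emph{from $w$ to $v$} is a tree of covers
whose root has slope $w$ and the site of $w$, together with a marked
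end of slope $v$.
\end{Def}

A cover may have no outgoing edges. Note also that if $v$ is a multiple
of $\nu_i$, the site of the marked end may be a double point on $D_i$.
The definition involves only the graph of the model.

\begin{Lem}
\label{finite}
In a tree of covers $\eta_e(H)$ is positive, and it decreases strictly
along every oriented path. The trees with a given root slope $w$ are
finite in number and can be listed effectively from the graph.
\end{Lem}
\begin{proof}
Adding up the relations at the vertices which follow an edge $e$, we
find that $\eta_e(H)$ is a sum of positive integers: one term $\eta(H)$
for each end, and one term $-\delta\,H\cdot D_i$ for each cover, in the
subtree with root $e$. This gives the first claim. It also shows that
$w(H)$ bounds the number of ends and of covers, the slopes of the ends
and the degrees of the covers. As splittings have at least two outgoing
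edges, their number is bounded too. The remaining slopes are determined
by the relations at the vertices.
\end{proof}

In particular every slope has a positive entry. The next lemma is a
combinatorial form of the Euler characteristic estimate of \cite{FP12}.

\begin{Lem}
\label{disc}
In a tree of covers $A(\eta_e)\ge1$, and $A(\eta_e)$ does not increase
along oriented paths. If there is a nontrivial tree from $w$ to $v$,
then $A(v)<A(w)$.
\end{Lem}
\begin{proof}
Put $\epsilon=0$ at a cover whose incoming edge has a double point as
its site, and $\epsilon=1$ at all other vertices. We claim that
$$A(\eta_\inc)-1\ \ge\ \epsilon+\textstyle\sum(A(\eta_e)-1).$$
This is clear at a splitting. At a cover, \eqref{adj} and \eqref{bal}
give $A(\eta_\inc)\ge\sum A(\eta_e)-\delta(r-2)$, and by \eqref{rh}
there are at least $\delta(r-2)+1+\epsilon$ outgoing edges. The claim
follows. Since $A\ge1$ on $\Sigma$, induction from the leaves gives the
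first statement. For the second, the slope $w$ has no negative entries,
so $\epsilon=1$ at the first vertex.
\end{proof}

\begin{Lem}
\label{graft}
If there are trees from $w$ to $w'$ and from $w'$ to $v$, then there is
a tree from $w$ to $v$.
\end{Lem}
\begin{proof}
If the marked end of the first tree has the site of $w'$, identify it
with the root of the second. Otherwise $w'$ is a multiple of some
$\nu_i$, and the site of the marked end is a double point $P\in D_i$.
So it is enough to show that a tree whose root has site $D_i$ can be
changed into one whose root has site $P$, keeping the slopes of the
root and of the ends.

We use induction on the number of vertices. If the tree is trivial,
change the site. If the first vertex is a splitting, apply the
induction hypothesis to its outgoing subtrees. If it is a cover, it has
an outgoing edge $e$ with site $P$. Detach $e$ together with its
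subtree, and give the incoming edge the site $P$ and the slope
$\eta_\inc-\eta_e$. This preserves the partitions and \eqref{bal}. Now
join this edge and $e$ by a splitting.
\end{proof}

\section{Contact orders stratify the space of arcs}
\label{strata}

\begin{Teo}
\label{main}
Let $(Y,D)$ be a model of a normal surface, and let $v,w\in\Sigma$. The
following are equivalent:
\begin{enumerate}
\item \label{meet} $N^\circ(w)\cap N(v)\ne\emptyset$.
\item \label{incl} $N(w)\subset N(v)$.
\item \label{tree} There is a tree of covers from $w$ to $v$.
\end{enumerate}
In particular, the inclusion $N(w)\subset N(v)$ can be decided in
finitely many steps from the graph of the model.
\end{Teo}

For prime divisors, it was known that one wedge with a transversal
special arc forces the inclusion (\cite{Bob}, \cite{FPP}). To prove the
theorem we need two propositions, which pass from wedges to trees and
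back.

\subsection{The tree of a wedge}

\begin{Pro}
\label{totree}
Let $w,v\in\Sigma$, with $w$ centred at $O$. If a wedge has its special
arc in $N^\circ(w)$ and its generic arc in $N^\circ(v)$, then there is
a tree from $w$ to $v$.
\end{Pro}
\begin{proof}
We may assume that $K$ is algebraically closed. Blow up the closed
point of $\Spec K[[s,t]]$ and further points above it, until the wedge
lifts to a morphism $\varphi:S\to Y$ and $\varphi^{-1}(D)\cup\{s=0\}$
has simple normal crossings. Then apply semistable reduction, that is,
extract a root of $s$, normalize and resolve. We may thus assume that
the fibre $s=0$ is reduced and nodal, and that the horizontal
components of $\varphi^{-1}(D)$ are sections through distinct smooth
points of it. The fibre consists of the strict transform $C_0$ of
$\{s=0\}$ and a tree of smooth rational curves $C_a$, which $\varphi$
maps into $\pi^{-1}(O)$.

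Take a vertex for each $C_a$, an edge for each node, oriented away from
$C_0$, and an end for each horizontal component. The site of an edge is
the smallest one containing the image of the corresponding point of the
fibre. To each curve in $S$ attach the vector $p\in\Z^I$ of its
multiplicities in the divisors $\varphi^*D_k$; for $C_0$ it is zero.
The slope of an end is the vector of its section, and the slope of an
edge from $a$ to $b$ is $p(b)-p(a)$. The root then has slope $w$ and
the site of $w$, and the end given by $t=0$ has slope $v$.

As the fibre is reduced, $-C_a^2$ is the number of nodes on $C_a$.
Therefore
$$\varphi^*Z\cdot C_a=\textstyle\sum\eta_e(Z)-\eta_\inc(Z).$$
If $\varphi$ contracts $C_a$, then all adjacent edges have the same
site and $\eta_\inc=\sum\eta_e$. Otherwise $C_a$ maps with some degree
$\delta$ onto an exceptional curve $D_i$, which must be rational, and
\eqref{bal} holds. In this case the fibre of $C_a\to D_i$ over
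$D_i\cap D_j$ is cut out by $\varphi^*D_j$. So its points correspond to
the adjacent edges with this site, and have the multiplicities of
Definition \ref{deftree}. The partitions are thus realized over $K$,
hence over $\C$, and the vertex is a cover.

Finally, delete every subtree which contains no ends and no covers. Its
slopes are all zero, so this affects none of the conditions. The
vertices of contracted curves which are left with only one outgoing
edge can be erased, and the other contracted curves give splittings.
\end{proof}

\subsection{Smoothing a tree}

\begin{Pro}
\label{towedge}
Let $w,v\in\Sigma$, with $w$ centred at $O$. If there is a tree from
$w$ to $v$, then $N(w)\subset N(v)$.
\end{Pro}

We use the following facts from K. Kato's theory
\cite[3.9, 3.14]{Kato}. Let $B_n=\Spec\C[s]/(s^{n+1})$, with the log
structure generated by $s$. An affine curve which is log smooth and
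integral over $B_n$ has a log smooth lifting to $B_{n+1}$. This lifting
is flat and unique up to isomorphism, and its automorphisms are the
sections of the relative log tangent sheaf of the special fibre. A
morphism $\varphi$ from the curve to $Y$, with the log structure given
by $D$, extends to the lifting. The extensions form a torsor under the
sections of $\varphi^*T_Y(-\log D)$ on the special fibre.

\begin{proof}
Assume that the tree is nontrivial. Let $\gamma:C_0\to Y$ be a morphism
from a smooth affine curve with $\gamma^*D_k=w_k\,o$ for all $k$, for
some point $o\in C_0$, and let $\bar t\in\O(C_0)$ be a local parameter
at $o$. Every finite jet on $Y$ comes from an algebraic curve, so the
arcs $\pi\circ\gamma$ obtained in this way are dense in $N(w)$. It is
enough to show that they lie in $N(v)$. We regard $C_0$ as attached to
an additional vertex $0$, from which the root starts.

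\emph{Step 1: lengths.} We choose a length $l_e>0$ for each edge which
is not an end. Put $p(0)=0$, and $p(b)=p(a)+l_e\eta_e$ if $e$ goes from
$a$ to $b$. We want $p(b)\ge0$, with support the set of components
through the site if $b$ is a splitting, and with support $\{i\}$ if $b$
is a cover of $D_i$.

Proceed from the root. If $a=0$, or if $p(a)$ is as required, then for
small $l>0$ the vector $p(a)+l\eta_e$ is positive on the components
through the site of $e$ and zero on the others. So a small rational
$l_e$ will do, unless $b$ is a cover of $D_i$ and $e$ has site
$D_i\cap D_j$. In that case $\eta_{e,j}<0$, hence $\eta_{e,i}>0$ and
$p_j(a)>0$, and we take $l_e=-p_j(a)/\eta_{e,j}$. After rescaling, all
lengths are integers.

\emph{Step 2: the special fibre.} For each vertex $b$, again starting
from the root, we construct a copy $C_b$ of $\P^1$, with distinct
points $x_e$ for the adjacent edges, and a morphism
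$\varphi_b:C_b\to Y$. The site of $e$ will be the smallest one
containing $\varphi_b(x_e)$. On $C_0$ we take $\varphi_0=\gamma$ and
the point $o$.

Let $a$ be the vertex preceding $b$, and let $P=\varphi_a(x_\inc)$. If
$b$ is a splitting, $\varphi_b$ is constant with value $P$. If $b$ is a
cover, $\varphi_b:C_b\to D_i$ realizes the given partitions over the
double points. This determines $x_e$ when the site of $e$ is a double
point. The other $x_e$ are chosen outside those fibres, subject only to
$\varphi_b(x_\inc)=P$. Gluing the two copies of each $x_e$ gives a
nodal curve $C\supset C_0$, with a marked point for each end, and a
morphism $\varphi:C\to Y$.

For each $k$ we choose a rational section $\sigma_{b,k}$ of
$\varphi_b^*\O_Y(D_k)$ with divisor
$$\textstyle\sum\eta_{e,k}\,x_e-\eta_{\inc,k}\,x_\inc .$$
If $p_k(b)=0$, and also on $C_0$, we take the pullback of the canonical
section. If $p_k(b)>0$, such a section exists because the divisor has
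the right degree, by the relation at $b$, and we are free to rescale
it.

For an edge $e$ from $a$ to $b$ with slope $\eta$, choose local
parameters $\tau$ on $C_a$ and $\tau'$ on $C_b$ at the node. We can
arrange that
\begin{equation}
\label{match}
\tau^{-\eta_k}\sigma_{a,k}\quad\text{and}\quad
(\tau')^{\eta_k}\sigma_{b,k}\quad\text{agree at the node, for all }k.
\end{equation}
Indeed, this is automatic if $D_k$ does not pass through the site.
Among the remaining indices at most one has $p_k(b)=0$. For that one
$\eta_k\ne0$, and we rescale $\tau'$. For the others we then rescale
$\sigma_{b,k}$.

Give $C$ the log structure generated by $s$ at ordinary points, by $s$
and a local parameter at the marked points, and by $s,\tau,\tau'$ with
$\tau\tau'=s^{l_e}$ at the nodes. It is log smooth and integral over
$B_0$. We make $\varphi$ a log morphism by sending a local equation $y$
of $D_k$ to $s^{p_k(a)}\,y\sigma_{a,k}$ on $C_a$. By \eqref{match}
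these expressions glue at a node: they are a unit times
$s^{p_k(a)}\tau^{\eta_k}$ if $\eta_k\ge0$, and a unit times
$s^{p_k(b)}(\tau')^{-\eta_k}$ if $\eta_k\le0$. They extend to the
marked points because the slopes of ends are nonnegative.

\emph{Step 3: there are no obstructions.} Let $T$ be the relative log
tangent sheaf of $C$, and let $\mathcal N$ be the cokernel of
$$d\varphi:T\longrightarrow\varphi^*T_Y(-\log D).$$
At a node, $d\varphi$ sends a generator to
$\sum\eta_k\,y_k\,\partial/\partial y_k$, where the $y_k$ are local
equations of the components through the site. This vector is not zero.
So $\mathcal N$ is invertible near the nodes, and its quotient
$\mathcal L$ by torsion is invertible on $C$.

We claim that $\mathcal L$ has nonnegative degree on each $C_b$. If
$\varphi_b$ is constant, $\mathcal L|_{C_b}$ is a quotient of a trivial
bundle. If $\varphi_b$ covers $D_i$, then $y_i\,\partial/\partial y_i$
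is a global section of $T_Y(-\log D)|_{D_i}$. It is generically
independent of the image of $d\varphi$, because $\varphi_b$ is not
constant, so it gives a nonzero section of $\mathcal L|_{C_b}$. This
proves the claim. Now remove the curves $C_b$ one at a time, starting
from the leaves. Since $H^1(\P^1,\O(d))=0$ for $d\ge-1$ and $C_0$ is
affine, we get $H^1(C,\mathcal L)=0$, and hence $H^1(C,\mathcal N)=0$.
In the same way $H^1(C,\O_C)=0$ and $H^0(C,\O_C)=\O(C_0)$.

Suppose that $(C,\varphi)$ has been lifted to $B_n$. Cover $C$ by two
affine open sets $U_1,U_2$, lift both of them and their morphisms to
$B_{n+1}$, and glue the two curves. The two morphisms differ by a
section of $\varphi^*T_Y(-\log D)$ on $U_1\cap U_2$. As
$H^1(C,\mathcal N)=0$, this section has the form
$d\varphi(\theta)+\theta_1-\theta_2$, with $\theta_i$ defined on $U_i$.
Correcting the gluing by $\theta$ and the morphisms by the $\theta_i$
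gives a lifting to $B_{n+1}$. In the limit we obtain a formal curve
$\mathcal C$, flat over $\C[[s]]$, with a log morphism to $Y$.

\emph{Step 4: the wedge.} As $H^1(C,\O_C)=0$, the ring
$R=H^0(\mathcal C,\O)$ is a flat deformation of $\O(C_0)$. Its
completion at $o$ is $\C[[s,t]]$, for any lift $t\in R$ of $\bar t$.
The homomorphism $\O(X)\to R$ therefore defines a wedge with special
arc $\pi\circ\gamma$.

The completed local ring of $\mathcal C$ at the point of the marked end
is $\C[[s,\tau]]$, with log structure generated by $s$ and $\tau$. In
it a local equation of $D_k$ becomes a unit times $s^{p_k}\tau^{v_k}$,
for some $p_k\ge0$. We have a local homomorphism
$\C[[s,t]]\to\C[[s,\tau]]$, and subtracting from $t$ an element of
$s\C[[s]]$ we may assume that $\tau$ divides $t$. If $\tau^2$ does not
divide $t$, then $\C((s))[[t]]=\C((s))[[\tau]]$. The generic arc of the
wedge then lies in $N^\circ(v)$, and the proof is complete.

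It remains to count the zeros of $t$. The completed local rings at the
nodes are the domains $\C[[\tau,\tau',s]]/(\tau\tau'-s^{l})$, so $t$
vanishes to finite order along each $C_a$. Dividing by that power of
$s$ and restricting gives a nonzero rational function $t_a$ on $C_a$,
regular outside the nodes. At a node from $a$ to $b$ write
$t=\sum_{i\in\Z}c_i(s)\tau^i$. The order of $t_a$ at the node is an
index $i$ which minimizes $\ord c_i$. The order of pole of $t_b$ is an
index $i'$ which minimizes $\ord c_{i'}+li'$. Hence $i'\le i$. Each
$t_b$ has as many zeros as poles, so by induction from the leaves $i$
is at least the number of zeros, outside the nodes, on the whole
subtree starting at $b$. For the root $i=1$. So there is at most one
zero in all, and $\tau^2$ does not divide $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $w$ is not centred at $O$. Then $w=q\nu_j$ with
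$D_j$ not exceptional, and $X$ and $\pi(D)$ are smooth at the centres
of the arcs in $N^\circ(w)$. Each of the three conditions says that
$v=q'\nu_j$ with $q'\le q$. So we assume that $w$ is centred at $O$.
Proposition \ref{towedge} shows that \ref{tree} implies \ref{incl},
which clearly implies \ref{meet}. We prove that \ref{meet} implies
\ref{tree} by induction on $w(H)$, and we may assume $w\ne v$.

Let $z$ be the generic point of an irreducible component of the locally
closed set $N^\circ(w)\cap N(v)$, and let $K$ be its residue field. We
claim that $2n-d_n(z)$ is bounded. Since $X$ is affine, there are
global sections $\xi_1,\xi_2$ of $T_Y(-\log D)$ which are independent
at the image of the generic point of $\Spec K[[t]]$ under $z$. They act
as derivations of $\O(X)$. For power series $g_1,g_2$ in $t$ without
constant term, the $t$-linear operator $\exp(g_1\xi_1+g_2\xi_2)$
converges $t$-adically and acts on the arcs of $X$ and of $Y$. It
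preserves contact orders with each $D_k$, so it preserves $N^\circ(w)$
and $N(v)$. Applying these operators to $z$ we get an irreducible
family in $N^\circ(w)\cap N(v)$ which contains $z$, and which therefore
lies in $\overline{\{z\}}$. On $n$-jets, the differential of this
family at $g_1=g_2=0$ is
$$(g_1,g_2)\longmapsto g_1\,\xi_1(z)+g_2\,\xi_2(z)\pmod{t^{n+1}}.$$
Since $\xi_1(z)$ and $\xi_2(z)$ are independent over $K((t))$, its rank
is at least $2n$ minus a constant. This proves the claim.

By Proposition \ref{csl} there is a wedge with special arc $z$ and
generic arc $z'\in N(v)$, $z'\ne z$. The arc $z'$ is centred on
$\pi(D)$ and is not contained in it, so $z'\in N^\circ(w')$ for some
$w'\in\Sigma$. By the choice of $z$ we have $w'\ne w$. Proposition
\ref{totree} gives a tree from $w$ to $w'$, so $w'(H)<w(H)$ by Lemma
\ref{finite}. By induction there is a tree from $w'$ to $v$, and Lemma
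\ref{graft} gives one from $w$ to $v$. The last statement of the
theorem follows from Lemma \ref{finite}.
\end{proof}

\begin{Rem}
By Lemma \ref{disc}, $N(w)\varsubsetneq N(v)$ implies $A(v)<A(w)$. The
curves of the minimal resolution have $A=1$, so we recover the theorem
of \cite{FP12}.
\end{Rem}

\begin{Exa}
Take the minimal resolution of a rational double point of type
$\mathbf D_4$, with central curve $D_0$ meeting $D_1,D_2,D_3$. Then
$N(k\nu_0)\subset N(\delta\nu_1)$ if and only if $k>\delta$. The
condition is necessary by Lemma \ref{disc}. For $k=\delta+1$, cover
$D_0$ by the Chebyshev polynomial of degree $\delta$, with
$\infty,1,-1$ placed at $D_1,D_2,D_3$. The pole gives an end of slope
$\delta\nu_1$. A simple point over $D_0\cap D_i$, $i=2,3$, gives an end
of slope $\nu_i$. Each of the $\delta-1$ double points gives an edge of
slope $2\nu_i-\nu_0$, which finishes at a cover of $D_i$ of degree one.
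Larger $k$ are reached by adding a splitting.
\end{Exa}

\section{Divisors over a smooth point}
\label{plane}

Assume now that $O$ is smooth. We refer to \cite{Cas} for infinitely
near points. A prime divisor $G$ over $O$ is obtained by blowing up a
unibranched cluster. A \emph{curvette} of $G$ is a branch whose strict
transform meets $G$ transversally at a general point. Let $m_p(G)$ be
its multiplicity at a point $p$ of the cluster. Then, counting $O$
among the free points,
$$A(G)=m_O(G)+\sum_{p\text{ free}}m_p(G).$$
For two prime divisors put
$$\pa{G}{G'}=\sum_p m_p(G)\,m_p(G'),$$
the sum running over the points common to both clusters. These numbers
are determined by the Enriques diagram of the union of the clusters. By
Noether's formula, $\pa{G}{G'}$ is the value of $\nu_{G'}$ on a general
curvette of $G$. In any model containing $G$, the divisor
$G^*=\sum\pa{G}{G'}G'$, summed over the exceptional curves, has degree
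$-1$ on $G$ and $0$ on the other exceptional curves. We extend the
pairing linearly to multiples of prime divisors, and set
$$\lambda_G(w)=\pa{G}{w}/\pa{G}{G}.$$
This is the largest $\lambda$ with $\lambda\nu_G\le w$ (see \cite{FJ}),
but we shall only use the formula.

The exceptional curves of a model form a tree, and we write $[E,F]$ for
the set of vertices on the path from $E$ to $F$, both included.

\begin{Teo}
\label{smooth}
Let $E$ and $F$ be prime divisors over a smooth point, and let $v$ and
$w$ be positive integer multiples of $\nu_E$ and $\nu_F$. Take any
model containing $E$ and $F$. Then $N(w)\subset N(v)$ if and only if
\begin{equation}
\label{ineq}
A(v)\le\lambda_G(w)\,A(G)\qquad\text{for all }G\in[E,F],
\end{equation}
with strict inequality for $G\ne E$.
\end{Teo}

\begin{Exa}
Let $E$ be the divisor of the first five points of the cusp $y^2=x^3$,
with multiplicities $2,1,1,1,1$. Then $A(E)=7$ and $\pa EE=8$. Let $w$
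be monomial with $w(x)=a\ge3$ and $w(y)=4$; the case $a=3$ is Ishii's
example \cite[4.3]{Ish}. For $a\ge4$ we have both $\nu_E\le w$ and
$A(E)<A(w)$. However, the path contains the divisor $G$ of the third
point, and $\lambda_G(w)A(G)=\frac43\cdot5<7$. So
$N(w)\not\subset N(\nu_E)$, however large $a$ is.
\end{Exa}

The proof uses the following well-known identity.

\begin{Lem}
\label{sep}
If $G\in[E,F]$, then $\pa EG\pa GF=\pa GG\pa EF$.
\end{Lem}
\begin{proof}
Assume $G\ne F$, and let $\Gamma$ be the connected component containing
$F$ of the tree with $G$ removed. The divisor $\pa GG E^*-\pa EG G^*$
has coefficient zero at $G$, and degree zero on every curve of
$\Gamma$. By negative definiteness, its coefficients on $\Gamma$
vanish.
\end{proof}

\begin{Rem}
\label{anymodel}
By Lemma \ref{sep}, \eqref{ineq} can be written
$A(v)\pa EG\le\pa Ew A(G)$. When a double point $G\cap G'$ is blown up,
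each side for the new curve is the sum of those for $G$ and $G'$. Other
blowing-ups do not change the path. So the condition in Theorem
\ref{smooth} does not depend on the model.
\end{Rem}

\subsection{The inequalities are necessary}

Let $D=\pi^{-1}(O)$ and assume $N(w)\subset N(v)$. By Theorem
\ref{main} there is a tree from $w$ to $v$. For every $G$, \eqref{bal}
shows that $\eta_e(G^*)$ is nonnegative and does not increase along
oriented paths. Therefore
\begin{equation}
\label{mono}
\eta_e(G^*)\le\pa Gw\qquad\text{for all edges }e.
\end{equation}
Among the curves of $[E,F]$ which minimize $\lambda_G(w)A(G)$, let $G$
be the nearest to $F$. It is enough to prove \eqref{ineq} for this $G$,
strictly if $G\ne E$; note that if $G=E$ the minimum is attained only
there. If $G=E$, apply \eqref{mono} to the marked end. If $G=F\ne E$,
apply Lemma \ref{disc}.

Otherwise let $G'$ be the neighbour of $G$ towards $F$, and consider
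the linear function
$$\psi(\eta)=A(\eta)-A(G)\,\frac{\eta(G^*)}{\pa GG}.$$
Clearly $\psi(\nu_G)=0$. Lemma \ref{sep} gives
$\lambda_G(w)=\lambda_{G'}(w)\pa G{G'}/\pa GG$, and
$\lambda_G(w)A(G)<\lambda_{G'}(w)A(G')$ by the choice of $G$. Hence
$\psi(\nu_{G'})>0$.

Follow the path from the root to the marked end. The sites of two
consecutive edges either coincide, or both lie on the curve covered by
the vertex between them. As $G$ separates $F$ from $E$, the path
contains a cover of $G$ whose incoming edge has site $G\cap G'$. The
slope $\eta$ of this edge has a negative entry at $G'$, so
$\psi(\eta)<0$. By Lemma \ref{disc} and \eqref{mono},
$$A(v)\le A(\eta)<A(G)\,\frac{\eta(G^*)}{\pa GG}\le\lambda_G(w)\,A(G).$$

\subsection{The inequalities are sufficient}

We shall build trees on a model adapted to $E$. Let $O_0=O$, and let
$O_1,\dots,O_h$ be the free points of the cluster of $E$ whose
immediate predecessor is a satellite. Let $G_j$ be the divisor of the
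predecessor of $O_j$, and put $G_{h+1}=E$. The cluster is cut into
blocks, the $j$-th one starting at $O_j$; each consists of free points
followed by satellites, and only the last may have no satellites. Choose
coordinates $(x_j,y_j)$ at $O_j$ such that $y_j=0$ goes through the
free points of the block and, if $j\ge1$, $x_j=0$ is $G_j$. Let $Y$ be
the blowing-up of the cluster. Let $D$ consist of the exceptional
curves and of the branches $x_0=0$ and $y_j=0$, $0\le j\le h$, which we
may take to be algebraic curves.

The blowing-ups of the $j$-th block are toric in $(x_j,y_j)$. Their
exceptional curves, together with $x_j=0$ and $y_j=0$, form a chain
$Q_j$. Taking the values on $(x_j,y_j)$, we identify its curves with
the rays of a regular subdivision of the first quadrant, its double
points with the two-dimensional cones, and slopes at its sites with
vectors in $\Z^2$. Every site belongs to some chain. For $1\le j\le h$
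the curve $G_j$ has three double points. It is the ray $(1,0)$ of
$Q_j$, and an interior ray $(n_j,m_j)$ of $Q_{j-1}$. As it comes from a
satellite point, $n_j\ge2$, and also $m_1\ge2$. On $Q_j$ we have
$$A(k,c)=A_jk+c,\qquad\text{where }A_0=1,\quad
A_j=A(G_j)=A_{j-1}n_j+m_j .$$
We shall use the basis
$$\e_j=(1,1-A_j),\qquad\f=(0,1),$$
whose two vectors have $A=1$. In $Q_{j-1}$,
$$G_j=n_j\e_{j-1}+n'_j\f,\qquad n'_j=A_j-n_j,$$
and $n_j,n'_j$ are coprime and at least $2$.

Say that $\eta$ is \emph{above} or \emph{below} an interior ray $\rho$
of $Q_j$ if $\det(\rho,\eta)$ is positive or negative. Thus $\f$ is
above, and $\e_j$ below, every interior ray. At a cover of $\rho$, an
edge whose site is a cone of $Q_j$ has multiplicity
$|\det(\rho,\eta)|$; its cone must be on the same side of $\rho$ as
$\eta$ if it is outgoing, and on the opposite side if it is incoming.
If $\rho=G_{j+1}$ with $j<h$, there are also edges in the first cone of
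$Q_{j+1}$. Such an edge, of slope $(k,c)$, has multiplicity $|c|$ and
value $kn_{j+1}$ on $x_j$. Once the multiplicities add up to $\delta$
at each double point, \eqref{bal} holds for all $Z$ not involving
$\rho$. It then suffices to check it on the divisor of $x_j$, where it
reads
\begin{equation}
\label{balx}
\eta_\inc(x_j)=\textstyle\sum\eta_e(x_j).
\end{equation}

The covers $u\mapsto u^\delta$ provide two moves.
\begin{enumerate}
\item[(T)] An edge whose cone is adjacent to an interior ray $\rho$,
and whose slope is on the other side of $\rho$, can be continued across
$\rho$ with the same slope. If $\rho=G_{j+1}$ with $j<h$, this produces
$\delta$ further edges of slope $\f$ in $Q_{j+1}$.
\item[(R)] A root of slope $w=\eta_1+\eta_2$ in $Q_j$, with $\eta_1$
not parallel to $w$, can be followed by two edges of slopes $\eta_1$
and $\eta_2$. If $w$ is interior to a cone, use a splitting. If it lies
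on an interior ray, use a cover of that ray, with further edges as in
(T); each $\eta_i$ then starts in the adjacent cone on its own side.
\end{enumerate}
Call $\eta\in\Z^2$ \emph{admissible} in $Q_j$ if for every
two-dimensional cone of $Q_j$ there is a tree of covers whose root has
that site and slope $\eta$. Sums of admissible vectors are admissible.
Every nonzero vector of the first quadrant is admissible: by (T) it can
be carried to a cone which contains it, where it is an end, and the
further edges of slope $\f$ are completed by descending induction on
$j$. In particular $\f$ and $\e_0$ are admissible.

\begin{Lem}
\label{data}
Let $1\le j\le h$, and let $\alpha,\beta\ge0$ and $c\ge1$ be integers.
Put $d=|\alpha n'_j-\beta n_j|$. Assume $c\le\alpha+\beta$, strictly if
$d=0$. Then there is a morphism $\P^1\to G_j$ of degree
$\delta=\max(\alpha n_j',\beta n_j)$ with $\alpha$ points of
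multiplicity $n_j'$ over the cone of $Q_{j-1}$ below $G_j$, with
$\beta$ points of multiplicity $n_j$ over the cone above, with one
point of multiplicity $d$ completing one of these fibres if $d\ne0$,
and with multiplicities $(c,1,\dots,1)$ over the first cone of $Q_j$.
\end{Lem}
\begin{proof}
Apply Proposition \ref{zannier}. In all cases
$c\le\ell-1\le\alpha+\beta$. If $\alpha$ and $\beta$ are positive, then
$g=1$ and $\delta\ge2\max(\alpha,\beta)\ge\alpha+\beta$. If one of them
is zero, then $\delta/g=\alpha+\beta$.
\end{proof}

Whenever we use this cover, the $\alpha$ and $\beta$ points carry
outgoing edges of slopes $\e_{j-1}$ and $\f$ in $Q_{j-1}$, and the
$\delta-c$ simple points carry outgoing edges of slope $\f$ in $Q_j$.
These slopes have the required multiplicities.

\begin{Lem}
\label{steps}
For $j\ge1$, every vector $(k,c)$ with $k\ge1$ and $A(k,c)\ge1$ is
admissible in $Q_j$. In particular $\e_j$ is admissible.
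\end{Lem}
\begin{proof}
By induction on $j$, we know that $\e_{j-1}$ is admissible. Subtracting
a multiple of $\f$, we may assume $c=1-kA_j<0$. By (T) the edge can be
carried to the first cone of $Q_j$. There it is the incoming edge of
the cover of Lemma \ref{data} with $\alpha=kn_j$ and $\beta=kn'_j$, at
a point of multiplicity $kA_j-1=\alpha+\beta-1$. Both sides of
\eqref{balx}, for $x_{j-1}$, equal $kn_j$, and all outgoing slopes are
admissible.
\end{proof}

Put $k_j=v(x_j)$. For $j<h$ the values of $v$ on $(x_j,y_j)$ are
$k_{j+1}G_{j+1}$, so
$$k_0A_0<k_1A_1<\dots<k_hA_h<A(v).$$
Let $v_j=(k_j,\,A(v)-k_jA_j)$, a vector of $Q_j$. Then $A(v_j)=A(v)$
and $v_h=v$. We say that an edge \emph{leads to $v$} if it is the root
of a tree of covers which has an end of slope $v$.

\begin{Lem}
\label{lead}
\begin{enumerate}
\item \label{l1} An edge of slope $v_j$, whose site is a cone of $Q_j$
below $G_{j+1}$, leads to $v$. For $j=h$ any cone is allowed.
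\item \label{l2} Let $j<h$ and
$\eta=k_{j+1}G_{j+1}+\alpha\e_j+\beta\f$, with $\alpha,\beta\ge0$. An
edge of slope $\eta$ leads to $v$ if its site is a cone of $Q_j$, this
cone and $\eta$ are on opposite sides of $G_{j+1}$, and
$A(\eta)\ge A(v)$. It also does if its site is $G_{j+1}$ and
$A(\eta)>A(v)$.
\end{enumerate}
\end{Lem}
\begin{proof}
By descending induction on $j$. For $j=h$, use (T). For $j<h$, claim
\ref{l1} is the case $\alpha=0$, $A(\eta)=A(v)$ of claim \ref{l2}. To
prove \ref{l2}, if the site is a cone, carry the edge by (T) until its
cone is adjacent to $G_{j+1}$. Use the cover of $G_{j+1}$ given by
Lemma \ref{data} with $c=A(v)-k_{j+1}A_{j+1}$; the hypothesis on
$A(\eta)$ is precisely the required bound on $c$. Our edge is the
incoming one, and corresponds to the point of multiplicity $d$ if
$d\ne0$. The point of multiplicity $c$ carries an outgoing edge of
slope $(k_{j+1},c)=v_{j+1}$. Both sides of \eqref{balx} equal
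$k_{j+1}n_{j+1}+\alpha$. The edge of slope $v_{j+1}$ lies in the first
cone of $Q_{j+1}$, so it leads to $v$ by induction, and the other
outgoing slopes are admissible.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{smooth}]
Assume the inequalities. Let $w'\in\Sigma$ be the vector of values of
$w$ on the components of $D$. The generic arc of $N(w)$ lies in
$N^\circ(w')$, so $N(w)\subset N(w')$. Blow up double points of $D$
until the divisor $F'$ of $w'$ appears. The centre of $w$ then lies on
$F'$ and on no other component. Hence, in a model containing $F$ as
well, $F'\in[E,F]$ and $\pa Gw=\pa G{w'}$ for all $G\in[E,F']$. By
Remark \ref{anymodel} the inequalities hold for $v$ and $w'$. So we may
assume $w\in\Sigma$, and by Theorem \ref{main} it suffices to find a
tree from $w$ to $v$.

The vector $w$ lies in the open quadrant of some $Q_j$. Put
$G=G_{j+1}=(n,m)$, and note that $G\in[E,F]$. At $O_j$ a curvette of
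$G$ has equation $x_j^M(y_j^n-\kappa x_j^m)$, with $\kappa$ general and
$M=0$ if $j=0$. So $\lambda=\lambda_G(w)$ is given by
\begin{equation}
\label{lam}
\lambda=
\begin{cases}
w(x_j)/n&\text{if $w$ is on or above $G$},\\
w(y_0)/m&\text{if $j=0$ and $w$ is below $G$.}
\end{cases}
\end{equation}
We distinguish three cases.

\emph{Case 1: $j\ge1$ and $w$ is below $G$.} Then $F\ne E$, and the
inequality at $F$ says $A(w)>A(v)$. The point of the ray $G$ with first
coordinate $k_j$ has $A\le A(v)$, so $w(x_j)>k_j$. By Lemma \ref{steps}
the vector $w-v_j$ is admissible. Apply (R) to $w=v_j+(w-v_j)$, and
then Lemma \ref{lead}.\ref{l1}.

\emph{Case 2: $j=h$, and either $h=0$ or $w$ is on or above $E$.} By
\eqref{lam}, the inequality at $E$ says that $w-v$ has nonnegative
coordinates. If $w$ is proportional to $v$, a trivial tree or a
splitting will do. Otherwise apply (R) to $w=v+(w-v)$, and then Lemma
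\ref{lead}.\ref{l1}.

\emph{Case 3: $j<h$, and either $j=0$ or $w$ is on or above $G$.} The
inequality at $G$ says $A(v)<\lambda A(G)$, so $\lambda>k_{j+1}$. If
$w=\lambda G$, apply Lemma \ref{lead}.\ref{l2} directly. Suppose that
$w$ is above $G$, and write $n'=n'_{j+1}$. Then $\lambda n$ is an
integer and $w=\lambda n\,\e_j+b\,\f$ with $b>\lambda n'$. Put
$$\eta=\lambda n\,\e_j+(\lceil\lambda n'\rceil-1)\,\f .$$
This vector is below $G$, and $\eta-k_{j+1}G$ is a nonnegative
combination of $\e_j$ and $\f$. Moreover $A(\eta)$ is the largest
integer smaller than $\lambda A(G)$, so $A(\eta)\ge A(v)$. Since
$w-\eta$ is a positive multiple of $\f$, we conclude by (R) and Lemma
\ref{lead}.\ref{l2}. If $j=0$ and $w$ is below $G$, the same argument
applies after exchanging $\e_0$ with $\f$ and $n$ with $n'=m$.
\end{proof}

Each case uses only one of the inequalities \eqref{ineq}, which
therefore implies all the others. By \cite{FPP}, Theorem \ref{smooth}
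also decides whether a curvette of $F$ admits a $\delta$-constant
deformation to curvettes of $E$.

\section{Contact loci}
\label{contact}

Let $X$ be again any normal surface, and let $\mathfrak a$ be a nonzero
ideal vanishing at $O$. For $m\ge1$, let $W_m$ be the set of arcs
centred at $O$ which have order at least $m$ along $\mathfrak a$.
Finding the components of such sets was Ishii's motivation
\cite[3.7]{Ish}. They have been described for plane branches \cite{Mou}
and for Newton nondegenerate plane curves \cite{ALMM}. The loci where
the order is exactly $m$ are treated in \cite{BBLBP} and \cite{Bod}.

Choose a model with $\mathfrak a\O_Y=\O_Y(-Z)$, $Z$ supported on $D$.
Let $V_m$ be the finite set of those $v\in\Sigma$ which are centred at
$O$, have all entries at most $m$, and satisfy $v(Z)\ge m$.

\begin{Cor}
The irreducible components of $W_m$ are the sets $N(v)$, where
$v\in V_m$ and there is no tree from $v$ to another element of $V_m$.
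\end{Cor}
\begin{proof}
By Theorem \ref{main}, it is enough to see that the $N(v)$, $v\in V_m$,
cover $W_m$. If $N^\circ(w)\subset W_m$, put $v_k=\min(w_k,m)$. Then
$v\in V_m$, and a trivial tree or a splitting goes from $w$ to $v$. A
nonconstant arc of $W_m$ contained in $\pi(D)$ lifts to a
non-exceptional component, with local equation $y=0$ say. Replacing its
coordinate $y$ by $st^m$ exhibits it as a limit of arcs of $W_m$ not
contained in $\pi(D)$. The constant arc is a limit of the
reparametrizations $t\mapsto st$ of any arc centred at $O$.
\end{proof}

If $O$ is smooth, the components of $W_m$ correspond to those of the
fibre over $O$ of the scheme of $(m-1)$-jets of the subscheme defined
by $\mathfrak a$. So the inequalities \eqref{ineq} determine these
components for every subscheme of a smooth surface, and in particular
for every plane curve.

\begin{thebibliography}{99}

\bibitem{ALMM} G. Abdallah, M. Leyton-\'Alvarez, B. Mourad and
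H. Mourtada, \emph{Jet schemes, Newton polygons and continued
fractions}, arXiv:2509.06095.

\bibitem{AR} M. Alberich-Carrami\~nana and J. Ro\'e, \emph{Enriques
diagrams and adjacency of planar curve singularities}, Canad. J. Math.
\textbf{57} (2005).

\bibitem{Boc} G. Boccara, \emph{Cycles comme produit de deux
permutations de classes donn\'ees}, Discrete Math. \textbf{38} (1982).

\bibitem{Bod} J. de la Bodega, \emph{The embedded Nash problem in
singular spaces: the case of surfaces}, arXiv:2408.01533.

\bibitem{BLM} D. Bourqui, K. Langlois and H. Mourtada, \emph{The Nash
problem for torus actions of complexity one}, arXiv:2203.13109.

\bibitem{BBLBP} N. Budur, J. de la Bodega, E. de Lorenzo Poza,
J. Fern\'andez de Bobadilla and T. Pe{\l}ka, \emph{On the embedded Nash
problem}, arXiv:2208.08546.

\bibitem{Cas} E. Casas-Alvero, \emph{Singularities of plane curves},
Cambridge University Press, 2000.

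\bibitem{Doc} R. Docampo, \emph{Arcs on determinantal varieties},
Trans. Amer. Math. Soc. \textbf{365} (2013).

\bibitem{ELM} L. Ein, R. Lazarsfeld and M. Musta\c t\u a,
\emph{Contact loci in arc spaces}, Compositio Math. \textbf{140}
(2004).

\bibitem{FJ} C. Favre and M. Jonsson, \emph{The valuative tree},
Lecture Notes in Math. 1853, Springer, 2004.

\bibitem{Bob} J. Fern\'andez de Bobadilla, \emph{Nash problem for
surface singularities is a topological problem}, Adv. Math.
\textbf{230} (2012).

\bibitem{FP12} J. Fern\'andez de Bobadilla and M. Pe Pereira,
\emph{The Nash problem for surfaces}, Ann. of Math. \textbf{176}
(2012).

\bibitem{FP18} J. Fern\'andez de Bobadilla and M. Pe Pereira,
\emph{The Nash problem from a geometric and topological perspective},
arXiv:1805.01418.

\bibitem{FPP} J. Fern\'andez de Bobadilla, M. Pe Pereira and
P. Popescu-Pampu, \emph{On the generalized Nash problem for smooth
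germs and adjacencies of curve singularities}, Adv. Math. \textbf{320}
(2017), 1269--1317.

\bibitem{dFD16} T. de Fernex and R. Docampo, \emph{Terminal valuations
and the Nash problem}, Invent. Math. \textbf{203} (2016).

\bibitem{dFD20} T. de Fernex and R. Docampo, \emph{Differentials on the
arc space}, Duke Math. J. \textbf{169} (2020).

\bibitem{Ish} S. Ishii, \emph{Maximal divisorial sets in arc spaces},
Adv. Stud. Pure Math. \textbf{50} (2008); arXiv:math/0612185.

\bibitem{Kato} K. Kato, \emph{Logarithmic structures of
Fontaine--Illusie}, Algebraic analysis, geometry, and number theory,
Johns Hopkins University Press, 1989, 191--224.

\bibitem{LJ} M. Lejeune-Jalabert, \emph{Arcs analytiques et
r\'esolution minimale des singularit\'es des surfaces
quasi-homog\`enes}, Lecture Notes in Math. 777, Springer, 1980.

\bibitem{Mou} H. Mourtada, \emph{Jet schemes of complex plane branches
and equisingularity}, Ann. Inst. Fourier \textbf{61} (2011).

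\bibitem{Nash} J. F. Nash, \emph{Arc structure of singularities}, Duke
Math. J. \textbf{81} (1995).

\bibitem{NS} T. Nishinou and B. Siebert, \emph{Toric degenerations of
toric varieties and tropical curves}, Duke Math. J. \textbf{135}
(2006).

\bibitem{PZ} F. Pakovich and A. Zvonkin, \emph{Minimum degree of the
difference of two polynomials over $\mathbb Q$, and weighted plane
trees}, arXiv:1306.4141.

\bibitem{Ple} C. Pl\'enat, \emph{\`A propos du probl\`eme des arcs de
Nash}, Ann. Inst. Fourier \textbf{55} (2005).

\bibitem{Reg} A. J. Reguera, \emph{A curve selection lemma in spaces of
arcs and the image of the Nash map}, Compositio Math. \textbf{142}
(2006); corrigendum, \textbf{157} (2021).

\bibitem{Roe} J. Ro\'e, \emph{Varieties of clusters and Enriques
diagrams}, Math. Proc. Cambridge Philos. Soc. \textbf{137} (2004).

\bibitem{Zan} U. Zannier, \emph{On Davenport's bound for the degree of
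$f^3-g^2$ and Riemann's existence theorem}, Acta Arith. \textbf{71}
(1995).

\end{thebibliography}

\end{document}
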